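\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
\newtheorem{maincorollary}[mainresult]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\bq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\eHK}{\operatorname{e}_{\mathrm{HK}}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\coker}{coker}
\setlist[enumerate]{label=(\arabic*),leftmargin=2.6em,itemsep=2pt}

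\title{The Frobenius invariants of algebraic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13A35. Secondary 13D40, 13H15, 68Q15}
\keywords{Hilbert--Kunz multiplicity, $F$-signature, Hilbert--Kunz series, Frobenius splitting series, space complexity}

\begin{document}

\begin{abstract}
In every prime characteristic $p$ we determine, up to rational functions, all Hilbert--Kunz series and all Frobenius splitting series of singularities defined by polynomials. They are the series whose coefficients can be computed in linear space by a machine that counts modulo $p$. Strongly $F$-regular hypersurfaces over $\F_p$ realize all of them. The limiting invariants can be prescribed exactly. Every real number $\gamma\ge1$ computable in sublinear space is the Hilbert--Kunz multiplicity of a strongly $F$-regular complete intersection defined by polynomials over $\F_p$, and every such number in $(0,1]$ is the $F$-signature of one. This includes all algebraic numbers in these ranges, as well as $\pi$, $\zeta(3)$ and $\log2$. Conversely, every value of either invariant is computable in linear space with counting modulo $p$.
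\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p$. An \emph{algebraic singularity} is the local ring $(A,\m)$ at the origin of a quotient $K[x_1,\dots,x_n]/I$, where $K$ is a perfect field of characteristic $p$. Write $\ell_e(A)$ for the length of $A/\m^{[p^e]}$ and $a_e(A)$ for the free rank of $F^e_*A$. Divided by $p^{e\dim A}$, these numbers converge to the Hilbert--Kunz multiplicity $\eHK(A)\ge1$ \cite{Mon83} and to the $F$-signature $s(A)\in[0,1]$ \cite{HL,Tuc}. Their generating functions
\[
 H_A(w)=\sum_{e\ge0}\ell_e(A)w^e,\qquad S_A(w)=\sum_{e\ge0}a_e(A)w^e
\]
are the Hilbert--Kunz series and the Frobenius splitting series. This paper addresses the question of which numbers and which series arise in this way.

Earlier work approached the question through examples. Monsky predicted an irrational multiplicity from a conjecture about a nodal cubic in characteristic two \cite{Mon08}, and Brenner proved that irrational multiplicities exist \cite{Bre}. Das, Landsittel and Pham found transcendental ones over uncountable algebraically closed fields of odd characteristic \cite{DLP}. Truong proved Monsky's conjecture \cite{Tru}. From it he obtained hypersurfaces over $\F_2$ whose two series are quadratic, or transcendental and $D$-finite, and one whose multiplicity and signature are transcendental and given by an elliptic period. Caminata constructed quadratic irrational multiplicities in every characteristic from abelian surfaces \cite{Cam}. Truong and Yen described the signatures in a family of sums of quartics \cite{TY}.

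The general answer is computational. Consider a nondeterministic Turing machine with a read-only input and a binary work tape, all of whose branches halt after using at most $S$ cells. We say that it decides \emph{in $p$-space $S$} the set of inputs for which the number of accepting branches is not divisible by $p$. An ordinary deterministic computation in space $S$ is a special case. A real number $\gamma$ is computable in $p$-space $S(n)$ if there are integers $g_n$ with $|\gamma-2^{-n}g_n|\le2^{-n}$ whose binary digits are decided in $p$-space $S(n)$ for large $n$. \emph{Linear} means $S(n)=O(n)$, and \emph{sublinear} means $S(n)=o(n)$.

\begin{mainresult}\label{main:values}
Let $\gamma>0$ be computable in sublinear $p$-space. There is a strongly $F$-regular complete intersection $A$, defined by polynomials over $\F_p$, such that
\[
 \eHK(A)=\gamma\quad\text{if }\gamma\ge1,\qquad s(A)=\gamma\quad\text{if }\gamma\le1 .
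\]
Conversely, the Hilbert--Kunz multiplicity and the $F$-signature of every algebraic singularity of characteristic $p$ are computable in linear $p$-space.
\end{mainresult}

The classical constants need far less space than the theorem allows. In particular, the algebraic values of both invariants are now completely determined.

\begin{maincorollary}\label{main:algebraic}
For every $p$, the algebraic numbers that are Hilbert--Kunz multiplicities of algebraic singularities over $\F_p$ are exactly those in $[1,\infty)$. Those that are $F$-signatures are exactly those in $[0,1]$. Moreover $\pi$, $\exp(1)$ and $\zeta(3)$ are multiplicities, and $1/\pi$ and $\log2$ are signatures.
\end{maincorollary}

Theorem~\ref{main:values} leaves a gap between sublinear and linear space, and we do not know whether every number computable in linear $p$-space occurs. The gap closes if the digits are prescribed and the base may vary. Call an integer sequence $(c_e)$ computable in linear $p$-space if $|c_e|\le2^{O(e)}$ and the sign and binary digits of $c_e$ are decided in $p$-space $O(e)$.

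\begin{mainresult}\label{main:digits}
Let $(c_e)$ be a sequence of zeros and ones, and put $\gamma_b=\sum_{e\ge1}c_eb^{-e}$. The following are equivalent.
\begin{enumerate}
\item The sequence is computable in linear $p$-space.
\item For some integer $b\ge3$, the number $\gamma_b$ is the $F$-signature of an algebraic singularity of characteristic $p$.
\item For every large integer $b$, it is the $F$-signature of an algebraic singularity over $\F_p$.
\end{enumerate}
The same holds with $2+\gamma_b$ and the Hilbert--Kunz multiplicity.
\end{mainresult}

For the two series we obtain a complete classification up to rational functions.

\begin{mainresult}\label{main:series}
For $F=\sum_e c_ew^e\in\Z[[w]]$ the following are equivalent.
\begin{enumerate}
\item The sequence $(c_e)$ is computable in linear $p$-space.
\item There are an algebraic singularity $A$ of characteristic $p$ and a polynomial $P\in\Q[q]$ with $\ell_e(A)=c_e+P(p^e)$ for all $e\ge1$.
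\item There is an algebraic singularity $A$ of characteristic $p$ such that $F$ lies in $\Q(w)+\Q(w)H_A$ or in $\Q(w)+\Q(w)S_A$.
\item There is a strongly $F$-regular hypersurface $A$, defined by a polynomial over $\F_p$, such that each of $H_A$ and $S_A$ has the form $a+bF$ with $a,b\in\Q(w)$ and $b\ne0$.
\end{enumerate}
\end{mainresult}

Thus, up to rational functions, the two kinds of series form the same class, and this class does not depend on the ground field. It contains every convergent $D$-finite series with integer coefficients, since the recurrence can be run in linear space. It also contains series with a natural boundary, such as $\prod_{n\ge1}(1-w^n)^{-1}$.

The proofs have three steps. In the middle degrees of $\F_p[s,t]/(s^q,t^q)$, the forms $s^2$, $st$ and $t^2$ act as a shift, the identity and the opposite shift. These operators run a counter of length $q-1$. Section~\ref{sec:ranks} isolates the middle degrees and so turns any computation in linear $p$-space into the rank of one polynomial matrix modulo Frobenius powers. Section~\ref{sec:jordan} inserts that matrix into an Artin--Schreier equation and finds the Jordan type of the resulting polynomial on every Frobenius quotient. Theorem~\ref{main:series} follows in Section~\ref{sec:series}. Finally, Section~\ref{sec:quadric} adds a quadric to bring both invariants close to $1$, and Section~\ref{sec:exact} uses the encoded computation to cancel the remaining error exactly.

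Computations were encoded in polynomial ideals by Mayr and Meyer \cite{MM}. The plan of reading a prescribed number from a normalized rank has its model in the work of Austin and Grabowski on $\ell^2$-Betti numbers \cite{Aus,Gra}. The treatment of sums in disjoint variables by Jordan blocks is due to Han and Monsky \cite{HM}.

\section{Ranks on Frobenius quotients}\label{sec:ranks}

From now on $k=\F_p$. The rank of an operator is its rank over the ground field.

\subsection{Space bounds}

We use three standard facts.
\begin{enumerate}[label=(S\arabic*)]
\item A machine working in constructible $p$-space $S_1$ may call a subroutine working in $p$-space $S_2$. The total $p$-space is at most $C_0(S_1+S_2)+O(1)$, where $C_0$ is an absolute constant.
\item If a matrix over $k$ has size $2^{O(e)}$ and its entries are computed in $p$-space $O(e)$, then so is its rank \cite{Mul,BDHM}.
\item Iterated sums, iterated products and quotients of integers of total length $n^{O(1)}$ are computed in deterministic space $O(\log n)$ \cite{HAB}. By Taylor expansion the same holds for $n$ digits of $\exp$ and $\log$ on a fixed compact interval. Space bounds add under composition, since intermediate digits can be recomputed when needed.
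\end{enumerate}
We recall the reason for (S1), following \cite{HRV}. Running the subroutine $p-1$ times in succession makes the number of accepting branches congruent to the answer $b\in\{0,1\}$. There is then also a machine with count $1+(p-1)b\equiv1-b$. The caller guesses the answer, runs the corresponding machine, and continues on its accepting branches. Right guesses have weight $1$ modulo $p$, and wrong guesses have weight $0$. Branches that loop or exceed the space bound after a wrong guess are rejected.

\begin{proposition}\label{prop:upper}
For an algebraic singularity $A$, the sequences $\ell_e(A)$ and $a_e(A)$ and the numbers $\eHK(A)$ and $s(A)$ are computable in linear $p$-space.
\end{proposition}
\begin{proof}
Let $I=(f_1,\dots,f_r)\subset K[x]$ and $q=p^e$. Then $\ell_e(A)$ is the dimension of the cokernel of the row $(f_i)$ on $K[x]/(x)^{[q]}$. By Fedder's formula, $a_e(A)$ is the dimension of the image of $I^{[q]}:I$ in the same quotient \cite{EY}. An element $g$ of this colon is a coordinate of a solution of the system $gf_i=\sum_jh_{ij}f_j^q$. The system has fixed size and degree $O(q)$, so its solutions are generated in degree $q^{O(1)}$ \cite{Her}. Hence $a_e(A)$ is a difference of two ranks. All these matrices have size $q^{O(1)}$. Up to sign, their nonzero entries are $1$, coefficients of the $f_i$, and $q$th powers of these coefficients.

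The coefficients lie in a finite extension of a rational function field $k(t_1,\dots,t_l)$. Restriction of scalars replaces each of them by a square matrix and multiplies ranks by a constant. After scaling the $f_i$, these square matrices have polynomial entries. The coefficients of their $q$th powers are sums over paths of length $q$, which are evaluated in $p$-space $O(e)$. All minors now have degree less than some $D=q^{O(1)}$. The substitution $t_i=t^{D^{i-1}}$ therefore preserves the ranks. By the Smith normal form, the rank over $k(t)$ is the rank on $k[t]/(t^{D^l+1})$ minus the rank on $k[t]/(t^{D^l})$. Now (S2) applies.

The normalized sequences converge with error $O(1/q)$. This is \cite[Theorem~1.8]{Mon83} for the multiplicity. For the signature we may assume $s(A)>0$, so that $A$ is a domain, and use \cite[Theorem~3.6]{PT}. Thus $n$ digits of either limit are obtained from one term with $e=O(n)$.
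\end{proof}

\subsection{The middle degrees}

Divide the variables of a polynomial ring over $k$ into groups, and let $\bq=(q_1,\dots,q_r)$ be a tuple of positive integers, one for each group. For a matrix $\Phi$ over this ring, $\Phi_\bq$ denotes its action modulo the $q_i$th powers of the variables in the $i$th group. We write $\Phi_q$ when all $q_i$ equal $q$. The quotient ring is Artinian Gorenstein, and its socle pairing makes the transpose of $\Phi$ adjoint to $\Phi$. In particular the two have the same rank.

Call a family of ideals $U_\bq$ in these quotients \emph{definable} if $U_\bq=\beta(\ker\alpha_\bq)$ for a fixed matrix $\alpha$ and a fixed row $\beta$, and both $\rk\alpha_\bq$ and $\dim U_\bq$ are polynomials in $\bq$. An example is $(t^{q-1})=\ker t$. The tensor product of definable ideals in disjoint variables is definable, since
\[
 \ker\alpha\otimes\ker\alpha'=\ker(\alpha\otimes1)\cap\ker(1\otimes\alpha').
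\]
The annihilator of a definable ideal is also definable. Indeed, by duality it is the projection of $\ker(\beta^{\mathsf T},\alpha^{\mathsf T})$ to the first coordinate, and this matrix has rank $\rk\alpha_\bq+\dim U_\bq$.

Put $C=k[s,t]/(s^q,t^q)$ and $\n=(s,t)$.

\begin{lemma}\label{lem:definable}
The ideal $L=t'^{\,q-1}(\n^{q+1},s')$ of $C[s',t']/(s'^q,t'^q)$ is definable.
\end{lemma}
\begin{proof}
Let $\Delta=st'-ts'$. We claim that for $f\in C$ one has $ft'^{\,q-1}\in(\Delta)$ exactly when $f\in\n^q$. For $a<q$,
\[
 s^at^{q-a}t'^{\,q-1}\equiv t^qs'^{\,a}t'^{\,q-1-a}=0\pmod\Delta,
\]
which gives one inclusion. If $f\neq0$ is homogeneous of degree less than $q$, the $q$th powers play no role in the bidegree of $ft'^{\,q-1}$. The irreducible polynomial $\Delta$ does not divide this product, and the claim follows.

The ideal $\Delta\ker(t'\Delta)=(\Delta)\cap(t'^{\,q-1})$ is bigraded. By the claim it agrees with $t'^{\,q-1}\n^q$ modulo $s't'^{\,q-1}$. Hence
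\[
 L=s\Delta\ker(t'\Delta)+t\Delta\ker(t'\Delta)+s'\ker t'.
\]
Its dimension is $q^2(q-1)+(q-1)(q-2)/2$. The rank of $t'\Delta$ is the rank of $\Delta$ modulo $t'^{\,q-1}$. On $k[s,t']/(s^q,t'^{\,q-1})$ the operator $st'$ has two Jordan blocks of each size $1,\dots,q-1$. On $k[t,s']/(t^q,s'^q)$ the operator $ts'$ has these blocks and one of size $q$. A pair of blocks of sizes $a,b$ contributes $\min(a,b)$ to the cokernel of $\Delta$. The total is a polynomial in $q$.
\end{proof}

Let $W_q$ have basis $\mathbf e_0,\dots,\mathbf e_{q-2}$, so that $W_1=0$. Let $J$ be the shift $\mathbf e_a\mapsto\mathbf e_{a+1}$, which kills the last vector, and let $J^*$ be its transpose. On $W_\bq=\bigotimes_iW_{q_i}$ we write $J_i,J_i^*$ for the operators on the $i$th factor.

\begin{proposition}\label{prop:shift}
Let $\Theta$ be a matrix of noncommutative polynomials over $k$ in $J_1,J_1^*,\dots,J_r,J_r^*$. There is a matrix $\Phi$ over a polynomial ring with $r$ groups of six variables such that $\rk\Phi_\bq-\rk(\Theta\mid W_\bq)$ is a polynomial in $\bq$.
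\end{proposition}
\begin{proof}
An entry $x+yz$ is the Schur complement of $\left(\begin{smallmatrix}x&y\\-z&1\end{smallmatrix}\right)$. Adding a row and a column in this way raises the rank by $\dim W_\bq$. By this device of Higman \cite{Hig}, we may assume that each entry of $\Theta$ is a linear combination of $1$, the $J_i$ and the $J_i^*$.

Identify both $C_{q-2}$ and $C_q$ with $W_q$, using the bases $s^at^{q-2-a}$ and $s^{a+1}t^{q-1-a}$. Then $st$, $s^2$ and $t^2$ act as $1$, $J$ and $J^*$. Taking products over $i$ gives a matrix $\Phi^0$, of degree two in each pair $s_i,t_i$, which induces $\Theta$ between these graded pieces. Put
\[
 X_q=\n^{q-2}C/\n^{q+1}C,\qquad X=\textstyle\bigotimes_iX_{q_i},
\]
with $X_1=k$. On $X$ the matrix $\Phi^0$ kills every multidegree other than $(q_i-2)_i$. Its rank on $X$ is therefore the rank of $\Theta$.

Adjoin to $C$ two pairs $s',t'$ and $s'',t''$ with vanishing $q$th powers. Let $L'$ and $L''$ be the corresponding ideals of Lemma~\ref{lem:definable}, each in its own four variables. The ideals
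\begin{align*}
 U&=(t'^{\,q-1})\otimes\ann L''=t'^{\,q-1}(t'',\,s''^{\,q-1}\n^{q-2}),\\
 U'&=\ann\bigl((t''^{\,q-1})\otimes\ann L'\bigr)=(L',t'')
\end{align*}
are definable. The module $(U+U')/U'$ is the image of $t'^{\,q-1}s''^{\,q-1}\n^{q-2}C$, and is isomorphic to $X_q$ over $C$. For $r$ groups, replace $U$ by $\bigotimes U_i$ and $U'$ by $\sum U_i'=\ann\bigotimes\ann U_i'$. These are definable, and $(U+U')/U'\simeq X$.

Write $U=\beta\ker\alpha$ and $U'=\beta'\ker\alpha'$. If $\Phi^0$ has $a$ columns and $b$ rows, set
\[
 \Phi=\begin{pmatrix}\Phi^0\beta^{\oplus a}&\beta'^{\oplus b}\\ \alpha^{\oplus a}&0\\0&\alpha'^{\oplus b}\end{pmatrix}.
\]
Its rank is $a\rk\alpha_\bq+b\rk\alpha'_\bq+\dim(\Phi^0U^{\oplus a}+U'^{\oplus b})$. The last term is $b\dim U'$ plus the rank of $\Phi^0$ on $X$.
\end{proof}

\subsection{Counter machines}

The second parameter in the next proposition will carry a program in Section~\ref{sec:exact}.

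\begin{proposition}\label{prop:machine}
Fix an integer $c\ge1$. Let $\mathcal L$ be a set of triples $(e,e',i)$, with $1\le e'\le e$ and $0\le i<2^{ce}$, which is decided in $p$-space $O(e)$. Put $\sigma(e,e')=\#\{i:(e,e',i)\in\mathcal L\}$, so that $\sigma(e,0)=0$. There are a polynomial $P$ over $\Q$ and a matrix $\Phi$ in two groups of variables, the second of size six, such that
\[
 \rk\Phi_{(p^e,p^{e'})}=\sigma(e,e')+P(p^e,p^{e'})\qquad(e\ge1,\ 0\le e'\le e).
\]
\end{proposition}
\begin{proof}
Put $q=p^e$ and $q'=p^{e'}$. A \emph{counter} is a space with an ordered basis and its shift $Z$. The operators $Z$ and $Z^*$ raise and lower the counter. The projections $1-ZZ^*$ and $1-Z^*Z$ test for its first and last values. Given a counter $V$, form $V\otimes k^2\otimes W_q$ and index the matrix units of $k^2$ by signs. The operator
\[
 ZE_{++}+(1-Z^*Z)E_{-+}+Z^*E_{--}+(1-ZZ^*)E_{+-}J
\]
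runs forward through $V$, returns, and then advances $W_q$. It is the shift of a counter of length $2(q-1)\dim V\ge q\dim V$. Thus matrices of polynomials in the $J_i,J_i^*$ provide counters longer than any fixed power of $q$.

Store the tapes of the machine for $\mathcal L$ as integers. In the usual way \cite{Min}, this gives a program with finitely many states and counters, whose values are at most $2^{O(e)}$, and with the same number of accepting branches. We let it start with $i$ in one counter and all others at zero. It finds $e$ and $e'$ by running through two additional counters $W_q$ and $W_{q'}$, and it rejects if $i\ge2^{ce}$. Before accepting, it restores the initial values of all counters. It then remains in its accepting state.

Let $N$ be the transition matrix of this program, tensored with the shift of a further counter that serves as a clock. Take the clock longer than the running time, which is $2^{O(e)}$. Then $N$ is nilpotent. Let $E_0$ project onto the initial configurations, with $i$ arbitrary and the clock at its first value. Let $E_1$ project onto the accepting configurations with the clock at its last value. The operator $E_1(1-N)^{-1}E_0$ sends the $i$th initial configuration to the $i$th final one, multiplied by the number of accepting branches. Its rank is $\sigma(e,e')$. Hence
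\[
 \Theta=\begin{pmatrix}1-N&E_0\\E_1&0\end{pmatrix}
\]
has rank $\sigma(e,e')$ plus the number of configurations, which is a polynomial in $q,q'$. This also holds for $e'=0$, when there are no configurations. Apply Proposition~\ref{prop:shift}, and merge all groups of variables except the one for $W_{q'}$.
\end{proof}

\section{A polynomial with prescribed Jordan type}\label{sec:jordan}

Let $\Phi$ be any matrix over $k[x_1,\dots,x_d]$. We attach to it a single polynomial. Put $\Psi=(1)\oplus\Phi$, so that $\Psi_{11}=1$. Take a variable $y_a$ for each row of $\Psi$ and a variable $y'_b$ for each column, and let $Y$ be the product of all of them. With four more variables $y_0,z,\eps_1,\eps_2$, define
\begin{equation}\label{eq:T}
\begin{gathered}
 G=\sum_{a,b}\Psi_{ab}\frac{Y^{p-1}}{y_ay'_b},\qquad \eps=\eps_1^p\eps_2-\eps_1\eps_2^p,\\
 \xi=z^p-(y_0Y)^{p-1}z-\eps G,\qquad T=y_0^p\,\xi .
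\end{gathered}
\end{equation}
Let $N$ be the total number of variables. Write $t_+=\max(t,0)$ and put
\[
 c=p^3(p+1)(p-1)^2,\qquad R_f=4p^{fd}+2\rk\Phi_{p^f}.
\]

\begin{theorem}\label{thm:jordan}
For $q=p^e$ and $j\ge0$, multiplication by $T^j$ modulo the $q$th powers of all the variables has rank $q^N\psi(j/q)$, where
\[
 \psi(t)=(1-pt)_+^2+c\sum_{f\ge2}p^{-f(N-2)}R_f\;t\,(p^{-f}-t)_+ .
\]
\end{theorem}

We first record the properties of $G$ and $\eps$ that enter the proof.

\begin{lemma}\label{lem:G}
Modulo the $p$th powers of the $y_a,y'_b$, one has $y_1y_1'G=Y^{p-1}$. Modulo these and the $p^f$th powers of the $x_i$, multiplication by $G$ has rank $R_f$.
\end{lemma}
\begin{proof}
The monomial $Y^{p-1}/(y_ay_b')$ kills every monomial in $y,y'$ that does not divide $y_ay'_b$. This gives the first statement. It also shows that the bihomogeneous operator $G$ vanishes outside the bidegrees $(0,0)$, $(1,0)$, $(0,1)$ and $(1,1)$ in $y,y'$. On the first and the last it has rank $p^{fd}$, because $\Psi_{11}=1$. On the other two it acts by $\Psi^{\mathsf T}$ and $\Psi$, each of rank $p^{fd}+\rk\Phi_{p^f}$.
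\end{proof}

\begin{lemma}\label{lem:moore}
Let $\rho(a)$ be the rank of $\eps^a$ on $k[\eps_1,\eps_2]/(\eps_1^q,\eps_2^q)$. If $b<q$ are powers of $p$ and $b\le a\le pb$, then
\[
 \rho(a)=(q-pb)\bigl(q+pb-(p+1)a\bigr).
\]
\end{lemma}
\begin{proof}
We use syzygies of three binary forms, as in \cite{MT}. The form $\eps_1^q\eps_2^b-\eps_2^q\eps_1^b$ is the $b$th power of a form vanishing on $\mathbb P^1(\F_p)$, so it is divisible by $\eps^b$. The same holds with $pb$ in place of $b$. The row $(\eps_1^q,\eps_2^q,\eps^a)$ therefore has two syzygies beginning with
\[
 \eps^{a-b}(\eps_2^b,-\eps_1^b)\qquad\text{and}\qquad(\eps_2^{pb},-\eps_1^{pb}).
\]
These four entries have determinant $-\eps^a$. By the Hilbert--Burch theorem the two syzygies form a basis. Their degrees are $q+(p+1)a-pb$ and $q+pb$. The resolution gives the colength $q(p+1)a-pb((p+1)a-pb)$, which we subtract from $q^2$.
\end{proof}

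\begin{proof}[Proof of Theorem~\ref{thm:jordan}]
The formula is clear for $j=0$, and both sides vanish for $pj\ge q$. Assume $0<pj<q$. Let $B$ be the quotient of $k[x,y,y',y_0]$ by $y_0^{q-pj}$ and the $q$th powers of the other variables. Put $D=B[\eps_1,\eps_2]/(\eps_1^q,\eps_2^q)$. The rank of $T^j=y_0^{pj}\xi^j$ is the rank of $\xi^j$ on $D[z]/(z^q)$.

Raising the definition of $\xi$ to successive $p$th powers gives
\[
 z^q=(y_0Y)^{q-1}z+\sum_{i=0}^{e-1}(y_0Y)^{q-p^{i+1}}\bigl(\xi^{p^i}+\eps^{p^i}G^{p^i}\bigr).
\]
In $D[z]/(\xi^j)$ the first term vanishes. So does each term containing $\xi^{p^i}$. For $p^i\ge j$ it is divisible by $\xi^j$, and for $p^i\le j$ it is divisible by $y_0^{q-pj}$. Hence $z^q$ equals the element
\[
 \zeta=\sum_{i=0}^{e-1}\eps^{p^i}\theta_i\in D,\qquad \theta_i=(y_0Y)^{q-p^{i+1}}G^{p^i}\in B .
\]
The ring $D[z]/(\xi^j)$ is free of rank $pj$ over $D$, so $D[z]/(z^q,\xi^j)$ has dimension $pj\dim D/(\zeta)$. Since $\dim D=(q-pj)q^{N-2}$, we obtain
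\begin{equation}\label{eq:rankT}
 \rk T^j=(q-pj)^2q^{N-2}+pj\,\rk(\zeta\mid D).
\end{equation}

Put $E_i=\theta_iB$ and $r_i=\dim E_i$. The factor $y_0^{q-p^{i+1}}$ generates an ideal of dimension $p(p^i-j)_+$ in $k[y_0]/(y_0^{q-pj})$. The other factor of $\theta_i$ is the $p^i$th power of $Y^{q/p^i-p}G$. Flatness of Frobenius in the $N-4$ variables $x,y,y'$ and Lemma~\ref{lem:G} give
\begin{equation}\label{eq:ri}
 r_i=p(p^i-j)_+\;p^{i(N-4)}R_{e-i}.
\end{equation}
For $i\le e-2$ set
\[
 h_i=y_0^{p^{i+2}-p^{i+1}}(y_1y_1')^{p^{i+1}}G^{p^i}.
\]
The $p^{i+1}$th power of the first congruence in Lemma~\ref{lem:G} gives $h_i\theta_{i+1}=\theta_i$. Also $h_i\theta_i=0$, since the exponent of $y_0$ in this product is at least $q$. Thus $E_i\subseteq E_{i+1}$, and $h_i$ maps $E_{i+1}$ onto $E_i$ and kills $E_i$.

For the moment regard $\eps$ as an indeterminate. Define $\nu_0=\eps$ and $\nu_{i+1}=\eps^{p^{i+1}}+\nu_ih_i$. Then $\zeta=\nu_{e-1}\theta_{e-1}$. We claim that the Smith form of $\nu_i$ on $E_i[\eps]$ has entries $\eps^a$, where $a$ runs through a multiset $\mathcal X_i$ of $r_i$ integers in $[0,2p^i]$ with sum $r_ip^i$. This is clear for $i=0$. Write $E_{i+1}=E_i\oplus E'\oplus E''$, where $E_i\oplus E'$ is the kernel of $h_i$, and identify $E''$ with $E_i$ by $h_i$. With $b=p^{i+1}$, the matrix of $\nu_{i+1}$ is
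\[
 \begin{pmatrix}\eps^b&0&\nu_i\\0&\eps^b&0\\0&0&\eps^b\end{pmatrix}.
\]
Independent changes of basis in the first and third summands diagonalize $\nu_i$ and preserve the scalar blocks. Each $a\in\mathcal X_i$ satisfies $a\le b$, so $\left(\begin{smallmatrix}\eps^b&\eps^a\\0&\eps^b\end{smallmatrix}\right)$ has Smith exponents $a$ and $2b-a$. Therefore
\begin{equation}\label{eq:fold}
 \mathcal X_{i+1}=\mathcal X_i\ \sqcup\ (2b-\mathcal X_i)\ \sqcup\ \{b\}^{\,r_{i+1}-2r_i},
\end{equation}
which proves the claim. A similar reflection occurs in the folding of continued fractions of lacunary series \cite{PS}.

Now $\rk(\zeta\mid D)=\sum_{a\in\mathcal X_{e-1}}\rho(a)$. The reflected part of \eqref{eq:fold} lies in $[b,pb]$, where $\rho$ is affine by Lemma~\ref{lem:moore}. Its contribution thus depends only on its cardinality and its sum. For $Z_i=\sum_{a\in\mathcal X_i}\rho(a)-r_i\rho(p^i)$ this gives
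\[
 Z_{i+1}-Z_i=r_i\bigl(\rho(p^i)-2\rho(b)+\rho(2b-p^i)\bigr)=p(p+1)(p-1)^2p^{2i}r_i ,
\]
because the slope of $\rho$ increases by $(p^2-1)b$ at $b$. Since $Z_0=0$ and $\rho(p^{e-1})=0$, we conclude that
\[
 \rk(\zeta\mid D)=p(p+1)(p-1)^2\sum_{i=0}^{e-2}p^{2i}r_i .
\]
Substitute this and \eqref{eq:ri} in \eqref{eq:rankT}, and put $f=e-i$. The terms of $\psi$ with $f>e$ vanish at $j/q$.
\end{proof}

\section{The two generating series}\label{sec:series}

Let $g\ne0$ be a polynomial in $N$ variables without constant term, and let $A$ be the hypersurface defined by $uv+g$. For $q=p^e$, Truong's formulas \cite[Proposition~5.1 and Lemma~5.2]{Tru} state that
\begin{equation}\label{eq:suspension}
 a_e(A)=q^N+2\sum_{j=1}^{q-1}\rk(g^j)_q,\qquad \ell_e(A)=2q^{N+1}-a_e(A).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main:series}]
Each of (2) and (4) implies (3). The Laurent coefficients of a rational function satisfy a linear recurrence with constant coefficients. Up to degree $e$ they can therefore be computed exactly in space $O(e)$, with a common denominator. Proposition~\ref{prop:upper} and (S1) show that (3) implies (1).

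Assume (1), and choose an integer $l$ with $|c_e|\le p^{le}$ for $e\ge1$. Apply Proposition~\ref{prop:machine} to the triples with $i<p^{le}-c_e$, and take $e'=e$. This gives a matrix $\Phi$ over some $k[x_1,\dots,x_d]$ such that $\rk\Phi_q+c_e$ is a polynomial in $q=p^e$ for $e\ge1$.

Let $A$ be the square-zero extension $k[x]\oplus\coker\Phi$, localized at the origin. For $e\ge1$ the ideal $\m^{[q]}$ is generated by the $x_i^q$. If $\Phi$ has $b$ rows, then $\ell_e(A)=(b+1)q^d-\rk\Phi_q$. This proves (2).

For (4), let $A$ be defined by $uv+T$, with $T$ as in \eqref{eq:T}. Insert Theorem~\ref{thm:jordan} in \eqref{eq:suspension}. The term $(1-pt)_+^2$ contributes a polynomial in $q$ for $e\ge1$. For the other terms use $\sum_jj(p^i-j)_+=(p^{3i}-p^i)/6$. Modulo $\Q(w)$ we find
\[
 S_A(w)\equiv\frac c3\left(\frac1{1-p^{N+1}w}-\frac1{1-p^{N-1}w}\right)\sum_{f\ge2}R_fw^f,
 \qquad \sum_{f\ge2}R_fw^f\equiv-2F,
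\]
and $H_A\equiv-S_A$. Finally $s(A)=2\int_0^1\psi\ge2/(3p)$. A ring with positive signature is strongly $F$-regular \cite{AL}.
\end{proof}

\section{Sums with a split quadric}\label{sec:quadric}

For a hypersurface $A$ with equation $uv+g$, we call
\[
 \delta(A)=1-s(A)=\eHK(A)-1
\]
its \emph{defect}. The two expressions agree by \eqref{eq:suspension}. To reach values near $1$ we need hypersurfaces of small defect that still record the ranks of $\Phi$.

For $m\ge2$ put $Q_m=u_1v_1+\dots+u_mv_m$. Let $B_m$ be the complete hypersurface defined by $Q_m$, and set
\[
 \delta_m=\delta(B_m),\qquad \delta_{m,e}=1-p^{-e(2m-1)}a_e(B_m).
\]
The normalized colength $\phi_m(j/q)=1-q^{-2m}\rk(Q_m^j)_q$ extends to a continuous concave function on $[0,1]$ \cite{MT,BST}. The next lemma uses the finite Cohen--Macaulay type of $B_m$, in the manner of Seibert \cite{Sei}.

\begin{lemma}\label{lem:quadric}
There is a rational number $r_m$ with $0<r_m\le1/p$ such that, for $\tau=p^{-f}$,
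\begin{equation}\label{eq:quadric}
 \tau\phi_m(\tau)=\tau^2(1+\delta_{m,f}),\qquad
 2\int_0^\tau\phi_m=\tau^2\bigl(1+\delta_{m,f}+\delta_{m+1}r_m^f\bigr).
\end{equation}
Moreover
\[
 p^{-2m}\le\delta_{m,1}\le\delta_m\le2\delta_{m,1}\le2(1-1/p)^m .
\]
The number $\delta_m$ is a quotient of two integers of length $O(m)$, which are computable from $m$ in space $O(\log^2m)$.
\end{lemma}
\begin{proof}
We may extend $k$ to its algebraic closure. Kn\"orrer periodicity for $g+uv$ holds in every characteristic \cite{Kno,Sol}. It is the equivalence of stable categories that sends a matrix factorization $(\alpha,\beta)$ of $g$ to the factorization of $g+uv$ with first matrix $\left(\begin{smallmatrix}\alpha&u\\-v&\beta\end{smallmatrix}\right)$. Start with $(u_1,v_1)$ and $(v_1,u_1)$. It follows that $B_m$ has exactly two nonfree indecomposable maximal Cohen--Macaulay modules $M_m^\pm$. They are interchanged by $u_1\leftrightarrow v_1$. Each has rank $2^{m-2}$ and $2^{m-1}$ generators, and
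\[
 M_{m+1}^\pm/(u_{m+1},v_{m+1})M_{m+1}^\pm\simeq M_m^+\oplus M_m^- .
\]

Suppose a proportion $x$ of the rank of a maximal Cohen--Macaulay $B_m$-module comes from nonfree summands. Its number of generators is then $1+x$ times its rank. By the symmetry between $M_m^+$ and $M_m^-$, the proportion for its Frobenius pushforward is $\delta_{m,1}+r_mx$, with a fixed rational $r_m$. Thus
\[
 \delta_{m,e}=\delta_{m,1}(1+r_m+\dots+r_m^{e-1}),
\]
and the proportion for $F_*^eM_m^\pm$ is $\delta_{m,e}+r_m^e$. Since $B_m$ is singular, $\delta_{m,1}\ge p^{-2m}$ by Kunz's theorem \cite{Kunz}. Convergence with error $O(p^{-e})$ now forces $|r_m|\le1/p$.

The first identity in \eqref{eq:quadric} counts the generators of $F_*^fB_m$. For the second, put $q=p^f$ and let $I\subset B_{m+1}$ be generated by $u_{m+1},v_{m+1}$ and the $q$th powers of the other variables. Decompose $F_*^eB_{m+1}$, reduce modulo $I$, and let $e$ tend to infinity. This gives
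\[
 \eHK(I)=q^{2m-1}\bigl((1-\delta_{m+1})(1+\delta_{m,f})+\delta_{m+1}(1+\delta_{m,f}+r_m^f)\bigr).
\]
On the other hand, modulo $p^e$th powers the operator $u_{m+1}v_{m+1}$ has one Jordan block of size $p^e$ and two of each smaller size. A block of size $j$ contributes $(qp^e)^{2m}\phi_m(j/(qp^e))$ to the colength of $I^{[p^e]}$. The resulting Riemann sum gives $\eHK(I)=2q^{2m+1}\int_0^\tau\phi_m$. This proves \eqref{eq:quadric}.

At level $q=p^2$ each $u_iv_i$ has a Jordan block of size one, and hence so does $Q_m$. Therefore $\phi_m(2/q)<2\phi_m(1/q)$. The concave function $\phi_m$ is thus not linear on $[0,1/p]$, and \eqref{eq:quadric} with $f=1$ gives $r_m>0$. In particular $\delta_m=\delta_{m,1}/(1-r_m)$ lies between $\delta_{m,1}$ and $2\delta_{m,1}$.

By Fedder's formula, $a_e(B_m)$ is the number of Jordan blocks of $Q_m$ of size $p^e$ at level $p^e$. At level $p$, each $u_iv_i$ has a block of size $p$ with a complement of dimension $p^2-p$. The tensor product of a block of size $p$ with a block of size at most $p$ is a sum of blocks of size $p$. Hence $pa_1(B_m)\ge p^{2m}-(p^2-p)^m$, which is the last inequality. Finally
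\[
 \delta_m=\delta_{m,1}^2/(2\delta_{m,1}-\delta_{m,2}).
\]
At each of the levels $p$ and $p^2$, passing from $Q_m$ to $Q_{m+1}$ multiplies the vector of block multiplicities by a fixed integer matrix. Repeated squaring and (S3) give the space bound.
\end{proof}

\begin{proposition}\label{prop:defect}
Let $A$ be the hypersurface defined by $Q_m+T$, with $T$ as in \eqref{eq:T} in disjoint variables. For $\lambda=r_mp^{-N}$,
\[
 \delta(A)=\delta_{m,1}+\delta_{m+1}r_m-c\,\delta_{m+1}\sum_{f\ge2}R_f\lambda^f .
\]
In particular $0\le\delta(A)\le2(1-1/p)^m$.
\end{proposition}
\begin{proof}
At level $q=p^e$, the number of Jordan blocks of $T$ of size $j$ is the second difference of the ranks in Theorem~\ref{thm:jordan}. Each such block contributes $q^{2m}\phi_m(j/q)$ to $\ell_e(A)$. Thus
\[
 \frac{\ell_e(A)}{q^{N+2m-1}}=q\sum_{j=1}^{q}\Bigl(\psi\bigl(\tfrac{j-1}q\bigr)-2\psi\bigl(\tfrac jq\bigr)+\psi\bigl(\tfrac{j+1}q\bigr)\Bigr)\phi_m\bigl(\tfrac jq\bigr).
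\]
The right side is linear in $\psi$. For the summand $(1-pt)_+^2$ it tends to $2p^2\int_0^{1/p}\phi_m$. For $t(\tau-t)_+$, with $\tau=p^{-f}$, it is bounded in absolute value by $3\tau$ and tends to $\tau\phi_m(\tau)-2\int_0^\tau\phi_m$. Since $R_f=O(p^{fd})$ and $N\ge d+6$, we may pass to the limit term by term. Now use \eqref{eq:quadric} and the bounds in Lemma~\ref{lem:quadric}.
\end{proof}

\section{Prescribing the multiplicity and the signature}\label{sec:exact}

Both $\ell_e$ and $a_e$ are multiplicative under tensor products over $k$ of hypersurfaces, localized at the origin. For $a_e$ this follows from Fedder's formula, which identifies it with the rank of the $(q-1)$st power of the product of the equations. We approximate a given number by a tensor product of many quadrics and one hypersurface $Q_m+T$. The machine encoded in $T$ then computes the error of this approximation and removes it.

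\begin{theorem}\label{thm:exact}
For every $\eta\in(0,1)$ there is $\vartheta>0$, depending only on $p$ and $\eta$, with the following property. Let $\gamma>0$ be computable in $p$-space $\vartheta n$, with $|\gamma-1|\ge\eta$. Then there is a strongly $F$-regular complete intersection $A$, defined by polynomials over $\F_p$, with $\eHK(A)=\gamma$ if $\gamma>1$ and $s(A)=\gamma$ if $\gamma<1$.
\end{theorem}

\subsection{A universal family}

Nothing in this subsection depends on $\gamma$. Number the nondeterministic machines, and fix a universal one that preserves the number of accepting branches. After enlarging $C_0$, we may assume that it simulates $S$ cells within $C_0S$ cells, up to a term logarithmic in the input length and a constant depending on the simulated machine.

Define a set of triples $(e,e',i)$, with $i<2^e$, as follows. Put $\kappa=e-e'$ and reject if $\kappa=0$. Otherwise simulate, on the input $(e,\kappa,i)$, the machine whose number is the $2$-adic valuation of $\kappa$. Reject a branch if the simulation needs more than $e$ cells, or more steps than there are configurations with $e$ cells. This set is decided in $p$-space $O(e)$. Let $\sigma$, $P$ and $\Phi$ be given by Proposition~\ref{prop:machine}, and let $d$ be the number of variables of $\Phi$.

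For $\kappa\ge1$, let $\Phi^{(\kappa)}$ be obtained from $\Phi$ by replacing each of the six variables of the second group by its $p^\kappa$th power. Put $f'=(f-\kappa)_+$. Through this substitution, $k[x]/(x^{p^f})$ is free of rank $p^{f-f'}$ over $k[x]/(x^{p^{f'}})$. Hence
\begin{equation}\label{eq:kappa}
 \rk\Phi^{(\kappa)}_{p^f}=p^{6(f-f')}\bigl(\sigma(f,f')+P(p^f,p^{f'})\bigr).
\end{equation}

Fix $m\ge2$ with $2(1-1/p)^m<\eta/2$. Let $A_\kappa$ be the hypersurface of Proposition~\ref{prop:defect} for the matrix $\Phi^{(\kappa)}$. The numbers $N$ and $\lambda$ do not depend on $\kappa$, and $\lambda\le p^{-d-7}$. We obtain
\begin{equation}\label{eq:family}
 \delta(A_\kappa)=d_\kappa-b_\kappa\sum_{f>\kappa}\sigma(f,f-\kappa)\lambda^f,\qquad b_\kappa=2c\,\delta_{m+1}p^{6\kappa},
\end{equation}
where
\[
 d_\kappa=\delta_{m,1}+\delta_{m+1}r_m-c\,\delta_{m+1}\sum_{f\ge2}\bigl(4p^{fd}+2p^{6(f-f')}P(p^f,p^{f'})\bigr)\lambda^f .
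\]
The formula for $d_\kappa$ involves only $\kappa$ and fixed rational data. It does not involve the behavior of the simulated machine.

By \eqref{eq:kappa} and $\sigma(f,f')\le2^f$, the terms of the last series are $O(2^{-f})$, uniformly in $\kappa$. So (S3) computes $n\ge\kappa$ digits of $d_\kappa$ in space $O(\log n)$. The subtracted term in \eqref{eq:family} is nonnegative and tends to zero as $\kappa\to\infty$, because $2\lambda p^6<1$. Proposition~\ref{prop:defect} then gives $0\le d_\kappa<\eta/2$ for large $\kappa$.

\subsection{Removal of the error}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Use the upper sign if $\gamma>1$ and the lower sign if $\gamma<1$. The invariant in question then has the value $1\pm\delta$ on a hypersurface of defect $\delta$. Choose positive integers $C_1$ and $K$ with
\[
 (1-1/p)^{C_1}<2\lambda,\qquad \lambda^{1/K}>2^{-1/2}.
\]
They depend only on $p$ and $\eta$. Throughout the proof $\kappa$ is large.

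Put $\mu=C_1\kappa$ and $\varrho=1\pm\delta_\mu$. The number
\[
 L=\frac{\log\gamma-\log(1\pm d_\kappa)}{\log\varrho}
\]
is positive. Choose an integer $M$ with $L\le M\le L+2$. Since $\gamma\varrho^{-M}=(1\pm d_\kappa)\varrho^{L-M}$, we can write
\begin{equation}\label{eq:coarse}
 \gamma\varrho^{-M}=1\pm(d_\kappa-b_\kappa\omega_0),\qquad 0\le b_\kappa\omega_0\le4\delta_\mu .
\end{equation}
Set $f_0=\kappa+1$. Lemma~\ref{lem:quadric} and the choice of $C_1$ give $\omega_0\le(2\lambda)^{f_0}$.

We expand $\omega_0$ along the levels $f_{l+1}=f_l+\lceil f_l/K\rceil$. Given $0\le\omega_l\le(2\lambda)^{f_l}$, choose an integer $\sigma_l$ and define $\omega_{l+1}$ by
\[
 0\le\sigma_l\le\omega_l\lambda^{-f_l}\le\sigma_l+2,\qquad \omega_{l+1}=\omega_l-\sigma_l\lambda^{f_l}.
\]
Then $\sigma_l\le2^{f_l}$. By the choice of $K$ we also have $0\le\omega_{l+1}\le2\lambda^{f_l}\le(2\lambda)^{f_{l+1}}$. The construction therefore continues, and
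\begin{equation}\label{eq:expansion}
 \omega_0=\sum_{l\ge0}\sigma_l\lambda^{f_l}.
\end{equation}

The slack in these inequalities means that no exact comparison of real numbers is needed. We choose $M$ and $\sigma_l$ by rounding approximations of $L$ and $\omega_l\lambda^{-f_l}$ with error at most $1/2$. These approximations are produced from the given approximations of $\gamma$ by one fixed algorithm, so every recomputation makes the same choices.

We now bound the space needed for $\sigma_l$ in terms of $f=f_l>\kappa$. To compute $\sigma_l$ we need $O(f)$ digits of $\omega_l$. To compute $n$ digits of $\omega_l$ we need $\sigma_{l-1}$ and $n+2$ digits of $\omega_{l-1}$. This recursion has depth $O(l)=O(\log f)$, all numbers in it have length $O(f)$, and each step takes space $O(\log f)$ by (S3). At its base we need $M$ and $O(f)$ digits of $\omega_0$. Since $\delta_\mu\ge p^{-2\mu}$, these are obtained from $O(f)$ digits of $\gamma$, $d_\kappa$ and $\delta_\mu$, using arithmetic and the functions $\exp$ and $\log$ on compact intervals. Lemma~\ref{lem:quadric} supplies $\delta_\mu$ in space $O(\log^2f)$.

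Altogether we use deterministic space $O(\log^2f)$, with calls for at most $C_2f$ digits of $\gamma$. For large $\kappa$ the constant $C_2$ depends only on $p$ and $\eta$, since the size of $\gamma$ affects the required precision only by an additive constant. Put $\vartheta=1/(2C_0^2C_2)$.

By (S1) there is a single machine that, on input $(f,\kappa,i)$ with $\kappa$ large, decides whether $f=f_l$ and $i<\sigma_l$ for some $l$. The universal machine simulates it within $f/2+O(\log^2f)$ cells, uniformly in $\kappa<f$. Now choose $\kappa$ large, with $2$-adic valuation equal to the number of this machine. For $f>\kappa$ no branch of the simulation is cut off. Therefore $\sigma(f,f-\kappa)$ equals $\sigma_l$ when $f=f_l$, and is zero otherwise. Equations \eqref{eq:family}, \eqref{eq:coarse} and \eqref{eq:expansion} give
\[
 \gamma=(1\pm\delta_\mu)^M\bigl(1\pm\delta(A_\kappa)\bigr).
\]
Let $A$ be defined by the equation of $A_\kappa$ and $M$ copies of $Q_\mu$, all in disjoint variables. This complete intersection has the required invariant. Every factor has defect less than one, so $s(A)>0$ and $A$ is strongly $F$-regular \cite{AL}.
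\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:values} and Corollary~\ref{main:algebraic}]
For $\gamma=1$ take a regular ring. Otherwise Theorem~\ref{thm:exact} applies, since a sublinear bound is eventually below $\vartheta n$. The converse is Proposition~\ref{prop:upper}.

Newton's method gives $n$ digits of a real algebraic number after $O(\log n)$ steps, hence in space $O(\log^2n)$ by (S3). The numbers $\pi$, $\exp(1)$, $\log2$ and $\zeta(3)$ are sums of hypergeometric series with rational terms that converge at least geometrically. By (S3) they and their reciprocals are computable in logarithmic space. Finally $k[x]/(x^2)$ has signature zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:digits}]
Assume (1), and take $\vartheta$ from Theorem~\ref{thm:exact} with $\eta=1/2$. To obtain $n$ digits of $\gamma_b$ we need $c_e$ only for $e\le n/\log_2b+O(1)$. By (S1) and (S3), both $\gamma_b$ and $2+\gamma_b$ are computable in $p$-space $\vartheta n$ when $b$ is large. Since $0\le\gamma_b\le1/2$, Theorem~\ref{thm:exact} gives (3) for both invariants. If $\gamma_b=0$, the signature is again realized by $k[x]/(x^2)$.

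Clearly (3) implies (2). Under (2), Proposition~\ref{prop:upper} shows that $\gamma_b$ is computable in linear $p$-space. The number $b^e\gamma_b$ exceeds the integer $\sum_{f\le e}c_fb^{e-f}$ by an amount in $[0,1/2]$. Thus $O(e)$ digits of $\gamma_b$ determine this integer, and its residue modulo $b$ is $c_e$. This proves (1).
\end{proof}

\begin{thebibliography}{BDHM}
\bibitem[AL]{AL} I.~M. Aberbach and G.~J. Leuschke, \emph{The $F$-signature and strong $F$-regularity}, Math. Res. Lett. \textbf{10} (2003).
\bibitem[Aus]{Aus} T.~Austin, \emph{Rational group ring elements with kernels having irrational dimension}, Proc. Lond. Math. Soc. \textbf{107} (2013).
\bibitem[BST]{BST} M.~Blickle, K.~Schwede and K.~Tucker, \emph{$F$-signature of pairs: continuity, $p$-fractals and minimal log discrepancies}, J. Lond. Math. Soc. \textbf{87} (2013).
\bibitem[Bre]{Bre} H.~Brenner, \emph{Irrational Hilbert--Kunz multiplicities}, arXiv:1305.5873.
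\bibitem[BDHM]{BDHM} G.~Buntrock, C.~Damm, U.~Hertrampf and C.~Meinel, \emph{Structure and importance of logspace-MOD class}, Math. Systems Theory \textbf{25} (1992).
\bibitem[Cam]{Cam} A.~Caminata, \emph{Irrational Hilbert--Kunz multiplicities from abelian surfaces}, arXiv:2612.22099.
\bibitem[DLP]{DLP} Das, Landsittel and Pham, preprint on transcendental Hilbert--Kunz multiplicities (2026), as cited in \cite{Tru,Cam}.
\bibitem[EY]{EY} F.~Enescu and Y.~Yao, \emph{The lower semicontinuity of the Frobenius splitting numbers}, Math. Proc. Cambridge Philos. Soc. \textbf{150} (2011).
\bibitem[Gra]{Gra} \L.~Grabowski, \emph{On Turing dynamical systems and the Atiyah problem}, Invent. Math. \textbf{198} (2014).
\bibitem[HM]{HM} C.~Han and P.~Monsky, \emph{Some surprising Hilbert--Kunz functions}, Math. Z. \textbf{214} (1993).
\bibitem[Her]{Her} G.~Hermann, \emph{Die Frage der endlich vielen Schritte in der Theorie der Polynomideale}, Math. Ann. \textbf{95} (1926).
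\bibitem[HRV]{HRV} U.~Hertrampf, S.~Reith and H.~Vollmer, \emph{A note on closure properties of logspace MOD classes}, Inform. Process. Lett. \textbf{75} (2000).
\bibitem[HAB]{HAB} W.~Hesse, E.~Allender and D.~A.~M. Barrington, \emph{Uniform constant-depth threshold circuits for division and iterated multiplication}, J. Comput. System Sci. \textbf{65} (2002).
\bibitem[Hig]{Hig} G.~Higman, \emph{The units of group-rings}, Proc. London Math. Soc. \textbf{46} (1940).
\bibitem[HL]{HL} C.~Huneke and G.~J. Leuschke, \emph{Two theorems about maximal Cohen--Macaulay modules}, Math. Ann. \textbf{324} (2002).
\bibitem[Kn\"o]{Kno} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. \textbf{88} (1987).
\bibitem[Kun]{Kunz} E.~Kunz, \emph{Characterizations of regular local rings of characteristic $p$}, Amer. J. Math. \textbf{91} (1969).
\bibitem[MM]{MM} E.~W. Mayr and A.~R. Meyer, \emph{The complexity of the word problems for commutative semigroups and polynomial ideals}, Adv. Math. \textbf{46} (1982).
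\bibitem[Min]{Min} M.~L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.
\bibitem[Mo1]{Mon83} P.~Monsky, \emph{The Hilbert--Kunz function}, Math. Ann. \textbf{263} (1983).
\bibitem[Mo2]{Mon08} P.~Monsky, \emph{Rationality of Hilbert--Kunz multiplicities: a likely counterexample}, Michigan Math. J. \textbf{57} (2008).
\bibitem[MT]{MT} P.~Monsky and P.~Teixeira, \emph{$p$-fractals and power series I}, J. Algebra \textbf{280} (2004).
\bibitem[Mul]{Mul} K.~Mulmuley, \emph{A fast parallel algorithm to compute the rank of a matrix over an arbitrary field}, Combinatorica \textbf{7} (1987).
\bibitem[PT]{PT} T.~Polstra and K.~Tucker, \emph{$F$-signature and Hilbert--Kunz multiplicity: a combined approach and comparison}, Algebra Number Theory \textbf{12} (2018).
\bibitem[PS]{PS} A.~J. van der Poorten and J.~Shallit, \emph{Folded continued fractions}, J. Number Theory \textbf{40} (1992).
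\bibitem[Sei]{Sei} G.~Seibert, \emph{The Hilbert--Kunz function of rings of finite Cohen--Macaulay type}, Arch. Math. \textbf{69} (1997).
\bibitem[Sol]{Sol} \O.~Solberg, \emph{Hypersurface singularities of finite Cohen--Macaulay type}, Proc. London Math. Soc. \textbf{58} (1989).
\bibitem[Tru]{Tru} H.~L. Truong, \emph{Monsky's nodal cubic and the arithmetic of Frobenius invariants}, arXiv:2611.30790.
\bibitem[TY]{TY} H.~L. Truong and H.~N. Yen, \emph{Ascending chains of $F$-signatures and the Brenner--Monsky quartics}, arXiv:2612.27920.
\bibitem[Tuc]{Tuc} K.~Tucker, \emph{$F$-signature exists}, Invent. Math. \textbf{190} (2012).
\end{thebibliography}

\end{document}
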